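\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\bf Theorem}
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{remark}[theorem]{\bf Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}(\kappa,\tau)}
\def\Nil{\mathrm{Nil}_3}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}

\begin{document}
\title{Complete stable surfaces of critical and supercritical mean curvature in $\mathbb{E}(\kappa,\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the complete stable surfaces of constant mean curvature $H$ in the homogeneous spaces $\E$ when $4H^2+\kappa\geq0$, with no hypothesis on their area growth, topology or conformal type. In particular, $\mathbb{H}^2\times\R$ contains no such surface with $H>1/2$, and the complete stable minimal surfaces of the Heisenberg space are the vertical planes and the entire graphs.
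\end{abstract}

\section{Introduction.}
The simply connected homogeneous $3$-manifolds with a four-dimensional isometry group are the spaces $\E$, $\kappa\neq4\tau^2$. They fiber over the simply connected surface of curvature $\kappa$, with bundle curvature $\tau$ and a unit vertical Killing field $\xi$. By an {\sl $H$-surface} we mean a connected immersed surface $\Sigma\subset\E$ with a global unit normal $N$ and constant mean curvature $H$. If $S$ is its shape operator, $\Sigma$ is {\sl stable} when
\begin{equation*}
\int_\Sigma\left(|\nabla f|^2-qf^2\right)d\Sigma\geq0\quad\text{for all }f\in C^\infty_0(\Sigma),\qquad q=|S|^2+\mathrm{Ric}(N).
\end{equation*}
Complete stable $H$-surfaces are abundant when $4H^2+\kappa<0$. We are concerned with the remaining values of $H$:
\begin{quote}
Find all complete stable $H$-surfaces in $\E$ with critical ($4H^2+\kappa=0$) or supercritical ($4H^2+\kappa>0$) mean curvature.
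\end{quote}
The case $H=\tau=0$ is covered by Fischer-Colbrie and Schoen \cite{FS}. Three other cases are the subject of well known conjectures.
\begin{itemize}
\item In $\mathbb{H}^2\times\R$, Nelli and Rosenberg \cite{NR} proved that there are no examples with $H>1/\sqrt3$. Meeks, P\'erez and Ros \cite{MPR} lowered this bound by a non-explicit amount. The conjectured bound is $1/2$, see \cite{MPR,MPRo}.
\item In the Heisenberg space $\Nil=\mathbb{E}(0,\tau)$, Daniel, Meeks and Rosenberg \cite{DMR} conjectured that a complete stable minimal surface is a vertical plane or an entire graph.
\item In the Berger spheres no examples are expected for any $H$, see \cite{MP}. The difficult spheres are those of negative scalar curvature.
\end{itemize}
For general $\E$, non-existence is known when $3H^2+\kappa>\tau^2$, see \cite{R,MPR}. Manzano, P\'erez and Rodr\'iguez \cite{MPRo} solved the problem for surfaces of parabolic conformal type. For recent work on two neighbouring questions, the growth of entire graphs in $\Nil$ and closed surfaces which are stable under a volume constraint, see \cite{Ma} and \cite{EM}.

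Here we solve the problem in general. If $H^2+\tau^2>0$, there are no supercritical examples, and the critical ones are entire graphs or vertical cylinders (Theorem \ref{main}). This proves the three conjectures above.

Our setup resembles the method of Mart\'inez and Mart\'inez-Trivi\~no \cite{MM} for translating solitons; see also \cite{D2,FM}. One writes a first order system for the Gauss map $G$, separates the modulus of $G$ from its argument, and reads the integrability condition as the closedness of a $1$-form. The resulting equations are singular on the equator $|G|=1$, and our task is to show that the Gauss map of a stable surface cannot cross it. We regard the closed form as a flat connection on the unit tangent bundle, defined on each side of the equator. With a positive Jacobi function we deform the two halves into a single connection of positive curvature, and then we bound its holonomy. The logarithm of a positive Jacobi function is used as in \cite{FS}. The monotonicity of the holonomy of a positively curved connection is familiar from contact topology \cite{ET}, and our reference connection is a perturbation of that of the Prytz planimeter \cite{F}.

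Section 2 contains the equations for the Gauss map. In Section 3 we prove the holonomy bound, and in Section 4 we construct the connections. The classification and its consequences are obtained in Section 5.

\section{The Gauss map equation}
Let $\Sigma$ be an $H$-surface with $H^2+\tau^2>0$. After a homothety we may assume
$$4H^2+4\tau^2=1,\qquad\text{and we put}\qquad\delta=4H^2+\kappa .$$
Let $J$ be the rotation by $\pi/2$ on $\Sigma$. For tangent vectors we write $Y\times Z=\langle JY,Z\rangle$ and $*Z=\langle JZ,\cdot\rangle$. Thus $d(*Z)=\dv Z\,d\Sigma$, and we define $\curl Z$ by $d\langle Z,\cdot\rangle=\curl Z\,d\Sigma$.

The function $\nu=\langle N,\xi\rangle$ is real analytic and satisfies $\Delta\nu+q\nu=0$. By \cite{D},
\begin{gather*}
\nabla_Y\xi^\top=\nu(S-\tau J)Y,\qquad \nabla\nu=-(S+\tau J)\xi^\top,\\
K=\det S+\tau^2+(\kappa-4\tau^2)\nu^2,\qquad \mathrm{Ric}(N)=\kappa-2\tau^2-(\kappa-4\tau^2)\nu^2 .
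\end{gather*}
Put $T=2(H+\tau J)\xi^\top$ and $A=2(H+\tau J)(S-\tau J)$. These are the data of Daniel's sister surface in a product space. Since $2(H+\tau J)$ is a rotation, we obtain

\begin{proposition}
$A$ is symmetric, $\operatorname{tr}A=1$ and, with $t=|T|=\sqrt{1-\nu^2}$,
\begin{gather}
\nabla_YT=\nu AY,\qquad\nabla\nu=-AT,\label{system}\\
K=\det A-(1-\delta)\nu^2,\qquad q=\nu^2+\delta t^2-2\det A.\label{Kq}
\end{gather}
\end{proposition}

As $\dv T=\nu$, the analytic set $\{t=0\}$ has measure zero. Outside it we write
$$\nu=\sin\phi,\quad t=\cos\phi,\quad e=T/t,\quad g=Ae,\quad a=\langle g,e\rangle,\quad m=|g|^2 .$$
A prime will denote the derivative with respect to $\phi$.

\begin{lemma}\label{ldiv}
Let $u>0$ satisfy $\Delta u+qu=0$ and put $X=\nabla\log u$. On $\{t>0\}$ we have $q=\nu^2+2m-2a+\delta t^2$, and
\begin{equation}\label{omega}
\omega:=\langle\nabla e,Je\rangle=*\Big(\frac\nu t(e-g)\Big),\qquad \curl e=-\frac\nu t\,g\times e .
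\end{equation}
If $w,b,c$ are functions of $\phi$ and
\begin{equation}\label{field}
Z=-wX+b\,g+c\,e,
\end{equation}
then
\begin{equation}\label{div}
\dv Z=w(|X|^2+q)+w'\langle X,g\rangle+\frac{b\nu}t(q-m)-b'm+\frac{c\nu}t(1-a)-c'a .
\end{equation}
\end{lemma}
\begin{proof}
Since $A$ is symmetric with trace one, $AJe=J(e-g)$ and $\det A=a-m$. From \eqref{system}, $\nabla\phi=-g$ and $\nabla_Ye=\frac\nu t\langle AY,Je\rangle Je$. This gives \eqref{omega} and $\dv e=\frac\nu t(1-a)$. From $g=-\nabla\nu/t$ and $\Delta\nu=-q\nu$ we get $\dv g=\frac\nu t(q-m)$. Finally, $\dv X=-q-|X|^2$.
\end{proof}

\begin{remark}\label{flat}{\rm
By \eqref{div}, the field $Z=(g-\nu^2e)/t$ satisfies $\dv Z=\delta\nu$. For a minimal surface in $\Nil$ with left invariant Gauss map $G$, one has $|G|=t/(1+\nu)$, and $*Z$ is, up to sign, the closed form $d\arg G$. This is the flat connection that will be deformed in Section 4.}
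\end{remark}

\section{A rotation estimate}
In this section $\Sigma$ is any complete non-parabolic surface diffeomorphic to $\R^2$, with bounded curvature and positive injectivity radius. A {\sl disc} is a compact domain bounded by a piecewise smooth Jordan curve.

\begin{lemma}\label{collar}
There is $\epsilon>0$ such that every compact set lies in the interior of a disc $D$ with the following properties.
\begin{itemize}
\item[(i)] $\partial D$ is a geodesic polygon with interior angles less than $\pi$.
\item[(ii)] The outer normal segments of length $\epsilon$ along each side sweep out an embedded rectangle. These rectangles meet $D$ only along their bases, and they meet each other only at the vertices of $D$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $\epsilon$ so that balls of radius $4\epsilon$ are embedded discs on which the squared distance to the centre is strictly convex. We also require that solutions of $j''+Kj=0$, $j(0)=1$, $j'(0)=0$, along geodesics satisfy $j\geq1/2$ on $[0,\epsilon]$. Take a polygonal disc $D_0$ of diameter greater than $8\epsilon$ containing the given set in its interior. We minimize length among the essential loops of $\Sigma\setminus\operatorname{int}D_0$.

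A minimizing sequence stays in a compact set. Otherwise $D_0$ would be surrounded by loops of bounded length going to infinity. Their unit neighbourhoods have bounded area, so we would obtain cut-off functions of bounded energy whose gradients have disjoint supports. Averaging them would show that $\Sigma$ is parabolic.

Hence there is a minimizer $\gamma$. It is simple, since at a double point it would split into two shorter loops, one of them essential. Thus $\gamma$ is a geodesic polygon bounding a disc $D\supset D_0$, and (i) holds because $\gamma$ cannot be shortened outside $D$.

Suppose that a point $x\notin D$ with $\operatorname{dist}(x,D)\leq\epsilon$ is joined to $D$ by two minimizing segments. Together with an arc $\gamma_1\subset\gamma$ they bound a disc $D_1$ outside $D$. By minimality, $\gamma_1$ has length at most $2\epsilon$. Let $y$ be an interior point of $\gamma_1$ at maximal distance from $x$. Then $D_1$ lies in the strictly convex ball with centre $x$ whose boundary passes through $y$. This is impossible, since the angle of $D_1$ at $y$ is at least $\pi$. As there are no focal points, the normal segments of length $\epsilon$ are the unique minimizing segments to $D$, and (ii) follows.
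\end{proof}

A {\sl connection} $\Phi$ assigns to each unit vector $\mathbf v\in T_p\Sigma$ a linear form $\Phi_{\mathbf v}$ on $T_p\Sigma$. We require it to be affine in $\mathbf v$, bounded and locally Lipschitz. A unit field along a curve $\gamma$ is {\sl parallel} if $\nabla_{\dot\gamma}\mathbf v=\Phi_{\mathbf v}(\dot\gamma)J\mathbf v$. If $\alpha$ is the angle of $\mathbf v$ in an orthonormal frame with connection form $\omega$, this equation reads $d\alpha=\Omega$, where $\Omega=\Phi-\omega$. The {\sl curvature} of $\Phi$ is the function $F$, defined almost everywhere on the unit tangent bundle by
\begin{equation}\label{curv}
F\,d\Sigma=d\Omega+\Omega\wedge\partial_\alpha\Omega ,
\end{equation}
where $d$ is taken at fixed $\alpha$. It does not depend on the frame.

Given a disc $D$ and a frame on it, parallel transport along the positively oriented boundary is an increasing homeomorphism $h$ of the $\alpha$-line which commutes with translation by $2\pi$. We put
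$$\rot_\Phi(D)=\lim_{n\to\infty}\frac{h^n(\alpha)-\alpha}n .$$
This number is monotone in $h$, and does not depend on the frame or on the starting point.

\begin{proposition}[Rotation estimate]\label{rotation}
Let $\Phi^\theta$, $0\leq\theta\leq1$, be a family of connections, continuous in the uniform norm, whose curvatures satisfy $F\geq c_0>0$. Assume that $\Phi^0_{\mathbf v}=*Z+\lambda\langle J\mathbf v,\cdot\rangle$ for a vector field $Z$ and a constant $\lambda\geq\sup|Z|$. Then $\rot_{\Phi^\theta}(D)\leq2\pi$ for every $\theta$ and every disc $D$.
\end{proposition}
\begin{proof}
The second term of \eqref{curv} is continuous. So mollification approximates $\Phi^\theta$, uniformly on a given compact set, by smooth connections with $F\geq c_0/2$. In the two comparisons below we may therefore take $\Phi=\Phi^\theta$ smooth, with $F\geq c_0/2$.

Let $(x,y)$ be coordinates with $d\Sigma=j\,dy\wedge dx$, $j>0$, and write $\Omega=\Omega_1dx+\Omega_2dy$. Let $\alpha=f(x,y,\beta)$ solve $\partial_yf=\Omega_2(x,y,f)$ with $f(x,0,\beta)=\beta$. Parallel transport keeps $\beta$ constant along the $y$-lines. Along the $x$-lines it is given by $d\beta/dx=\widetilde\Omega:=(\Omega_1-\partial_xf)/\partial_\beta f$. Differentiating and using \eqref{curv},
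\begin{equation}\label{mono}
\partial_y\widetilde\Omega=\frac{F\,j}{\partial_\beta f}>0 .
\end{equation}
We apply this to the annulus between two discs, after rounding their corners. The comparison principle for ordinary differential equations gives
\begin{equation}\label{incl}
\rot_\Phi(D)\leq\rot_\Phi(D')\quad\text{if }D\subset\operatorname{int}D' .
\end{equation}

Now let $D$ be as in Lemma \ref{collar}, and let $D^+$ be the disc obtained by adding the rectangles to $D$. In Fermi coordinates on a rectangle we have $j\geq1/2$ and $\partial_\beta f\leq\exp(M\epsilon)$, where $M$ bounds $|\partial_\alpha\Phi^\theta|$ for all $\theta$. By \eqref{mono},
$$\widetilde\Omega(x,\epsilon,\beta)\geq\Omega_1(x,0,\beta)+\eta,\qquad\eta=\tfrac14c_0\epsilon\exp(-M\epsilon).$$
So, if $|\widehat\Phi-\Phi|<\eta$, transport by $\Phi$ along the three outer sides of the rectangle dominates transport by $\widehat\Phi$ along its base. Composing over all sides,
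$$\rot_{\widehat\Phi}(D)\leq\rot_\Phi(D^+).$$
Together with \eqref{incl}, this shows that the conclusion passes from $\Phi^\theta$ to every member of the family at distance less than $\eta$. As $\eta$ does not depend on $\theta$, it remains to treat $\Phi^0$.

By \eqref{incl} we may take $D$ as in Lemma \ref{collar}. Along a side $\gamma$, the angle $\vartheta$ from $\dot\gamma$ to a parallel field satisfies $\dot\vartheta=Z\times\dot\gamma-\lambda\sin\vartheta$. At the vertices $\vartheta$ jumps downwards. Hence the inequality $\vartheta\leq\pi/2$ is preserved. Since $\dot\gamma$ turns by $2\pi$ in each circuit, $\rot_{\Phi^0}(D)\leq2\pi$.
\end{proof}

\section{A family of positive connections}
We return to the setting of Lemma \ref{ldiv}, and assume that $\delta\geq0$, $\nu\not\equiv0$, and that $A$ and $X$ are bounded. We measure $\alpha$ from $e$. For vector fields $Z_+,Z_-,W$ consider
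\begin{equation}\label{Om}
\Omega=*\Big(\cos^2\frac\alpha2\,Z_++\sin^2\frac\alpha2\,Z_-\Big)-\sin\alpha\,\langle W,\cdot\rangle .
\end{equation}
By \eqref{curv}, its curvature is $F=F_+\cos^2\frac\alpha2+F_-\sin^2\frac\alpha2+F_\times\sin\alpha$, where
\begin{equation}\label{F}
F_\pm=\dv Z_\pm\pm\langle W,Z_\pm\rangle,\qquad F_\times=\tfrac12Z_+\times Z_--\curl W .
\end{equation}
A {\sl triple} $(Z_+,Z_-,\lambda)$ consists of two fields of the form \eqref{field}, with coefficients defined for $0\leq\phi<\pi/2$, and a constant $\lambda>0$. We then take $W=\lambda e$. The basic example is
$$E_\pm=-\beta X+\frac\nu t(g-e)\pm\lambda e,\qquad\beta\text{ constant}.$$
By \eqref{omega}, it represents the smooth connection $*(-\beta X)+\lambda\langle J\mathbf v,\cdot\rangle$. We call a triple {\sl admissible} if
\begin{itemize}
\item[(a)] for some $\beta$, the coefficients of $Z_\pm-E_\pm$ are smooth on $[0,\pi/2]$ and vanish at $\pi/2$;
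\item[(b)] at $\phi=0$, $(w_+,b_+,c_+)=\ell\,(w_-,-b_-,-c_-)$ for some $\ell>0$;
\item[(c)] $w_\pm+b_\pm\nu/t\geq0$.
\end{itemize}
By Lemma \ref{ldiv}, $F_\pm$ and $F_\times$ are quadratic polynomials in $(X,g)$. The constant $\delta$ enters only through the term $\delta t^2(w_\pm+b_\pm\nu/t)$ of $F_\pm$, which is non-negative by (c). {\sl From now on we omit this term.} By (a), the remaining coefficients are continuous on $[0,\pi/2]$. We call the triple {\sl positive} if $F>0$ for all $\alpha$, all $\phi\in[0,\pi/2]$ and all $X,g\in\R^2$.

\begin{lemma}\label{glue}
Let $0<k<1$. A positive admissible triple determines a connection on $\Sigma$ whose curvature is bounded below by a positive constant, and which is given by \eqref{Om} on $\{k\leq\nu<1\}$.
\end{lemma}
\begin{proof}
Fix a smooth function $\chi$ equal to $1$ near $0$ and to $0$ on $[1,\infty)$, and put $\varsigma=\frac12\chi(\nu/k)\log\ell$. On $\{0\leq\nu<1\}$ we use \eqref{Om} with the fields $\exp(\mp\varsigma)Z_\pm$ and $W=\lambda e+\nabla\varsigma$. By \eqref{F}, this multiplies $F_\pm$ by $\exp(\mp\varsigma)$ and does not change $F_\times$. So positivity is preserved.

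The equations of Section 2 are invariant under $(\nu,T)\mapsto(-\nu,-T)$, and on $\{-1<\nu\leq0\}$ we apply the same construction to these data. This changes the signs of $e$ and $g$, and replaces $\alpha$ by $\alpha+\pi$. By (b), the two expressions agree at $\nu=0$. Hence the connection is locally Lipschitz across the equator.

Near $\{t=0\}$ we have $|\nabla\phi|\leq C$ and $|\nabla e|+|\nabla g|\leq C/t$ locally. So, by (a), the connection differs from a smooth one by a term which is $O(t)$ and has locally bounded derivative. It therefore extends to a bounded, locally Lipschitz connection on $\Sigma$. The set $\{\nu t=0\}$ has measure zero and $(X,g)$ stays in a compact set, which gives the lower bound for the curvature.
\end{proof}

For $0<k\leq2/3$ put
$$\psi=\nu+kt,\qquad\psi_*=\nu-kt,\qquad r=kt/\psi\in[0,1],$$
and define
\begin{align}
Z^k_-&=-\frac{\psi^2}kX+\Big(\frac1t-\frac{1-k^2}k\nu t-2t^2\Big)g-\frac{\psi^2}t\,e,\label{Zm}\\
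Z^k_+&=-\Big(\frac{\psi_*^2}k+2kt^2\Big)X+\Big(\frac1t-\frac{1-k^2}k\nu t+2t^2\Big)g\label{Zp}\\
&\qquad-\Big(\frac{\psi_*^2}t-k^2t^2(6r-2)\Big)e.\nonumber
\end{align}
Both fields contain the field of Remark \ref{flat}. The triple $(Z^k_+,Z^k_-,2k)$ is admissible, with $\beta=1/k$ and $\ell=3$. Indeed, (a) follows from $1-\nu=t^2/(1+\nu)$, (b) is immediate, and $w_\pm+b_\pm\nu/t\geq k+\nu/t^2$.

\begin{proposition}\label{small}
The triple $(Z^k_+,Z^k_-,2k)$ is positive for $0<k\leq2/3$.
\end{proposition}
\begin{proof}
From \eqref{div} and \eqref{F},
\begin{equation}\label{Fm}
kF_-=|\psi(X+ke)+\psi'g|^2+k^2m+k^3\big(\nu(3-2t)+kt(2-t)\big).
\end{equation}
We introduce the variables
$$z=\psi^2,\quad x=\frac k\psi,\quad v=\nu\psi=z(1-r),\quad Y=\frac{X-ke}k+\frac{\psi'g}{k\psi},\quad\Gamma=\frac gz ,$$
and put $f_\bullet=F_\bullet/(kz)$. Using $r=tx$, $r'=-k/z$ and $t\psi'=1-v$, the formulas \eqref{omega}, \eqref{div} and \eqref{F} give
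\begin{align*}
f_-&=|Y+2e|^2+z|\Gamma|^2+R,\\
f_+&=|(1-2r)Y+2\Gamma|^2+2|rY-\Gamma|^2+z(6t^2-1)|\Gamma|^2+B\langle\Gamma,e\rangle+C,\\
f_\times&=\psi\,(Y+2e)\times(n\Gamma+2se)+2\psi\sigma\,\Gamma\times e,
\end{align*}
where
\begin{align*}
R&=x\big(2-t+(1-r)(1-t)\big),& n&=2+t(1-v)-3r(1-t),\\
B&=-4t^2+6r^2-6r\nu^2,& s&=\tfrac12r(1-t+3rt),\\
C&=2t^2(1-r)^2+x(3-5r)-r^2+6r^3,\!\!& \sigma&=1-r-\tfrac12(1-t)(1-v+2r+3r^2).
\end{align*}
Since $f_->0$, we have to prove that $f_\times^2<f_+f_-$. At $t=0$ we have
$$f_-=|Y+2e|^2+|\Gamma|^2+3k,\qquad f_+=|Y+2\Gamma|^2+|\Gamma|^2+3k,$$
and $f_\times=(Y+2e)\times\Gamma+(Y+2\Gamma)\times\Gamma$, so the Cauchy--Schwarz inequality suffices. Assume $t>0$. From $k\leq2/3$, $\psi\geq k$, $\nu^2=z(1-r)^2$ and $k^2t^2=zr^2$ we get
\begin{equation}\label{range}
z\Big(1-2r+\frac{13}4r^2\Big)\leq1,\quad z\leq\frac{13}9,\quad zr^2\leq\frac49,\quad t\geq r,\quad v\leq1+r .
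\end{equation}

Let $\varepsilon=r(1-r)$ if $r\leq1/2$, and $\varepsilon=0$ otherwise. Put $\sigma_0=\sigma-\varepsilon$ and $p=n-\sigma_0$. For any real $\mu$,
$$f_\times=\psi(Y+2e)\times(p\Gamma-sY)-\psi\sigma_0\,\Gamma\times(Y+\mu\Gamma)+2\psi\varepsilon\,\Gamma\times e .$$
By Cauchy--Schwarz, it is enough to prove for some $\mu$ that
\begin{equation}\label{goal}
f_+-z|p\Gamma-sY|^2-\sigma_0^2|Y+\mu\Gamma|^2-\frac{4z\varepsilon^2}R|\Gamma|^2>0 .
\end{equation}
Write
\begin{gather*}
\Psi=1-4r+6r^2,\quad\Theta=\Psi-zs^2,\quad h=(1-2r)p+2s,\quad j=p-s/r,\\
\rho=z(6t^2-1)-\frac{4z\varepsilon^2}R-\frac{B^2}{4C}.
\end{gather*}
We shall see below that $\Theta>0$ and $C>0$. We choose $\mu$ so as to complete the square in $Y$ in the first two terms of \eqref{goal}. The left hand side then becomes
$$(\Theta-\sigma_0^2)|Y+\mu\Gamma|^2+\frac{2+\Theta\rho-z(h^2+2r^2j^2)}\Theta|\Gamma|^2+\frac{|B\Gamma+2Ce|^2}{4C}.$$

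Next we bound $h$ and $j$. With
$$h_1=(1-2r)(2+r-v+\varepsilon)+3r^2,\qquad j_1=2-r/2-v+\varepsilon,$$
we have
\begin{gather*}
j=j_1-(1-t)(1-r)\big(1+\tfrac32r-\tfrac12z\big),\qquad h=h_1-(1-t)I,\\
I=r-\tfrac52r^2+3r^3+\tfrac12(1-2r)(1-v).
\end{gather*}
Hence $j_1\geq j\geq1-r+\frac32r^2-\frac v2>0$. If $r\leq1/2$, then $I\geq r(\frac12-\frac32r+3r^2)\geq0$ and $h=(1-2r)j+s/r\geq0$. If $r>1/2$, then \eqref{range} gives
\begin{equation}\label{range2}
z\leq\tfrac{16}{13},\qquad v\leq\tfrac8{13},\qquad t^2\geq\tfrac9{13},\qquad1-t\leq\nu^2\leq\tfrac8{13}(1-r).
\end{equation}
In that case $0<\frac12-\frac52r^2+3r^3\leq I\leq\frac32$ and $h_1\geq1-r$. Thus $0\leq h\leq h_1$ in both cases, and it remains to prove
\begin{equation}\label{two}
\Theta\geq\sigma_0^2\qquad\text{and}\qquad Q:=z(h_1^2+2r^2j_1^2)<2+\Theta\rho .
\end{equation}

\medskip\noindent{\sc Case A: $0<r\leq1/2$.}
We have $z(1-v)=v(1-v)/(1-r)\leq\frac12$ and $z(2r+3r^2)\leq\frac72kt\psi\leq3t$. Since $1-t=z(1-r)^2/(1+t)$, it follows that $\sigma_0\geq0$. From $v\leq1+r$ we get $\sigma_0\leq1-2r+r^2t$. Therefore
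$$\Theta-\sigma_0^2\geq r^2\Big(2-\frac z4(1-t+3rt)^2-t(2-4r+r^2)\Big).$$
For fixed $r$ and $z$, the right hand side is concave in $t$ and positive at $t=0$ and $t=1$. So $\Theta>\sigma_0^2$. As $0<\Theta\leq\Psi$, it now suffices to prove that $Q<2$ and $Q<2+\Psi\rho$.

Here $h_1=(1-r)\big(2-2r^2-(1-2r)z\big)$ and $j_1\leq\frac{33}{16}-v$. If $r\leq1/3$, maximizing the two terms of $Q$ in $z$ gives
$$Q\leq\frac{32}{27}\,\frac{(1-r^2)^3(1-r)^2}{1-2r}+\frac{2r^2}{1-r}\,\frac4{27}\Big(\frac{33}{16}\Big)^3<\frac{32}{27}+\frac12<2 .$$
If $r=\frac12-y$ with $0\leq y\leq\frac16$, then $h_1\leq\frac34+y(\frac83-z)$ and $rj_1\leq1-\frac z4-\frac32y$. The resulting bound for $Q$ is convex in $y$, and its values at the endpoints are
$$z\Big(\frac9{16}+2\Big(1-\frac z4\Big)^2\Big)\qquad\text{and}\qquad z\Big(\frac{43}{36}-\frac z6\Big)^2+\frac{z(3-z)^2}8 .$$
On $[0,\frac{13}9]$ the first is increasing and less than $1.992$, and the second is less than $\frac43+\frac12$. So $Q<2$.

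To estimate $\rho$, note that $R\geq x(5-3t)/2$. Hence
$$\frac{4z\varepsilon^2}R\leq\frac{8rt(1-t^2)}{5-3t}\leq r,$$
because $8t^3-11t+5>0$ for $t\geq0$. Moreover
\begin{align*}
-B/2&=2t^2(1-r)+r(3-3r-t^2),\\
C&=2t^2(1-r)^2+3x(1-r)^2+xr\big((1-t)(1-3r)+3rt\big),
\end{align*}
and the last term is non-negative since $t\geq r$. So $C>0$ and, by Cauchy--Schwarz,
$$\frac{B^2}{4C}\leq2t^2+\frac{rt}3(3-t^2)^2\leq2t^2+r\Big(\frac12+\frac{17}{10}t\Big)\leq2t^2+r\Big(1+\frac32t^2\Big).$$
For the middle inequality, compare the concave function $t(3-t^2)^2/3$ with its tangent at $t=1/2$. Substituting $t^2=1-z(1-r)^2$, we see that $Q<2+\Psi\rho$ follows from
$$z\Lambda(v)<\tfrac92r+2r^2-21r^3,$$
where
$$\Lambda(v)=h_1^2+2r^2j_1^2-\Psi\big(5-6v(1-r)+(2+\tfrac32r)(1-r)^2\big).$$
The cubic on the right is positive. So, by \eqref{range}, it suffices that
$$\Lambda(v)<\Pi:=\big(\tfrac92r+2r^2-21r^3\big)\big(1-2r+\tfrac{13}4r^2\big).$$
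For fixed $r$, $\Lambda$ is convex in $v\in[0,1+r]$. At the endpoints,
\begin{align*}
\Pi-\Lambda(0)&=3-18r+40r^2-\tfrac{319}8r^3+48r^4-\tfrac{197}4r^5-6r^6\\
&\geq3(1-3r+2r^2)^2+r^2(1-4r+9r^2)>0,\\
\Pi-\Lambda(1+r)&=r^2\big(11-\tfrac{367}8r+80r^2-\tfrac{245}4r^3-6r^4\big).
\end{align*}
The last quartic is decreasing for $r\geq0$ and equals $1/32$ at $r=1/2$. This proves \eqref{two} in Case A.

\medskip\noindent{\sc Case B: $1/2<r\leq1$.}
By \eqref{range2}, $|\sigma_0|\leq1-r$. Since $s\leq\frac32r^2$, \eqref{range} gives
$$\Theta\geq\Theta_0:=(1-2r)^2+r^2>(1-r)^2\geq\sigma_0^2 .$$
Next, $h_1=(1-r)\big(2-r+(2r-1)z\big)\leq\frac53(1-r)$, because $zr^2\leq\frac49$ and $(3r-2)^2(r+1)\geq0$. Also $j_1^2\leq(2-\frac r2)^2-\frac{14}5v$. Therefore
$$Q-\Theta z(6t^2-1)\leq z(N_0-vN_1),$$
where
$$N_0=\tfrac{25}9(1-r)^2+2r^2\big(2-\tfrac r2\big)^2-5\Theta_0,\qquad N_1=\tfrac{28}5r^2-6(1-r)\Theta_0 .$$
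The function $N_0-2(1-r)$ is concave on $[\frac12,1]$, and it is negative and decreasing at $\frac12$. The function $N_1-\frac{13}{10}(1-r)$ is increasing and vanishes at $\frac12$. As $v\leq\frac8{13}$, we obtain
\begin{equation}\label{B1}
Q-\Theta z(6t^2-1)\leq2v-\tfrac{13}{10}v^2<\tfrac34 .
\end{equation}
On the other hand, $x-r=rz(1-r)^2/(t+t^2)\leq t^2(1-r)^2$ by \eqref{range} and \eqref{range2}. Hence $C\geq3r(1-2r+2r^2)$ and
$$\frac\Psi C\leq\frac1r\Big(1-\frac{2(1-r)}{3(1-2r+2r^2)}\Big),\qquad B=(6r-4)t^2-6r(1-r).$$
If $r\geq2/3$, then $\Psi/C\leq7/6$ and $|B|\leq2$. If $r\leq2/3$, then $\Psi/C\leq\frac{6r-1}{5r}\leq\frac85r$ and $rB^2\leq r(4-6r^2)^2\leq\frac{25}8$. In both cases $\Theta B^2/(4C)\leq5/4$. Adding this to \eqref{B1} proves \eqref{two}.
\end{proof}

We now join this family to a connection of the form required in Proposition \ref{rotation}. Take $\beta=3/2$ in $E_\pm$. By \eqref{div} and \eqref{F}, the triple $(E_+,E_-,\lambda)$ has
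\begin{equation}\label{FE}
F=\frac32\Big|X-\frac\lambda2\mathbf v\Big|^2+2\Big|g-\frac e2\Big|^2+\frac{\nu^2}2+\frac{5\lambda^2}8-\frac12 .
\end{equation}
It is admissible with $\ell=1$, and it is positive for $\lambda\geq4/3$.

\begin{proposition}\label{bridge}
Let $k=2/3$, $\lambda=4/3$ and $\beta=3/2$. For $0\leq\theta\leq\infty$ the fields
$$Z_+=\frac{Z^k_++3\theta E_+}{1+3\theta},\qquad Z_-=\frac{Z^k_-+\theta E_-}{1+\theta}$$
form, together with $\lambda$, a positive admissible triple.
\end{proposition}
\begin{proof}
The triple is admissible, with $\ell=3(1+\theta)/(1+3\theta)$. Put $D=Z^k_--E_-$ and $V=Z_+^k-E_++D$. The vector $\mathbf F=(F_+,F_-,F_\times)$ is affine in each of $Z_+$ and $Z_-$. It follows that
$$(1+\theta)(1+3\theta)\mathbf F(Z_+,Z_-)=(1+\theta)\mathbf F(Z^k_+,Z^k_-)+3\theta\mathbf M+3\theta^2\mathbf F(E_+,E_-),$$
where $\mathbf M$ has components
\begin{gather*}
M_+=F_+(E_+),\qquad M_-=\tfrac23F_-(Z^k_-)+\tfrac13F_-(E_-),\\
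M_\times=2X\times e+\tfrac13E_+\times D-\tfrac16V\times D .
\end{gather*}
By Proposition \ref{small} and \eqref{FE}, it suffices to show that $M_++2yM_\times+y^2M_-\geq0$ for all $y\in\R$.

Put $c=\frac{10}9+\frac{\nu^2}2$. By \eqref{Fm} and \eqref{FE},
\begin{align*}
M_+&=\tfrac32\big|X-\tfrac23e\big|^2+2m-2a+c,\\
M_-&\geq\big|\psi\big(X+\tfrac23e\big)+\psi'g\big|^2+\tfrac12\big|X+\tfrac23e\big|^2+\tfrac{10}9m-\tfrac23a+\tfrac c3+R_0,
\end{align*}
with $R_0=\frac{16}{81}+\frac8{27}\nu$. We replace $M_-$ by this lower bound. With $\gamma=t/(1+\nu)$, the coefficients of $X,g,e$ in $D$ and $V$ are
\begin{align*}
D_1&=\tfrac56t^2-2\nu t,& D_2&=\gamma-\tfrac56\nu t-2t^2,& D_3&=\nu\gamma+\tfrac43(1-\nu)-\tfrac49t,\\
V_1&=\tfrac13t^2,& V_2&=2\gamma-\tfrac53\nu t,& V_3&=2\nu\gamma-\tfrac89t+\tfrac49(6r-2)t^2 .
\end{align*}
The coefficients of $X\times g$, $X\times e$, $g\times e$ in $E_+\times D$ are
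\begin{align*}
P_1&=2+t^2+\tfrac5{12}\nu t-\tfrac32\gamma,\\
P_2&=\tfrac32\gamma-2+2\nu-\tfrac56t-2\nu^2+\tfrac72\nu t-\tfrac{10}9t^2,\\
P_3&=\tfrac59\nu-\tfrac43(1-\nu)\gamma-\tfrac56\nu^2-\tfrac89\nu t+\tfrac83t^2 .
\end{align*}
So $M_\times=L_1\,X\times g+L_2\,X\times e+L_3\,g\times e$, where
\begin{gather*}
L_1=\tfrac13P_1-\tfrac16(V_1D_2-V_2D_1),\qquad L_2=2+\tfrac13P_2-\tfrac16(V_1D_3-V_3D_1),\\
L_3=\tfrac13P_3-\tfrac16(V_2D_3-V_3D_2).
\end{gather*}

Let $w=\psi^2+\frac12$, and let $H_\pm$ be the minimum of $M_\pm$ over $X$. Then $H_+\geq c-\frac12$ and $H_-\geq\frac c3+R_0-\frac1{10}$. At the two minimizers $M_\times$ equals $o_\pm\,g\times e$, where
$$o_+=L_3-\tfrac23L_1,\qquad o_-=L_3+\tfrac23L_1-L_2\psi\psi'/w .$$
Minimizing in $X$ and using $\psi^2+\psi'^2=13/9$, we find
\begin{align*}
\big(\tfrac32+wy^2\big)&\min_X\big(M_++2yM_\times+y^2M_-\big)\\
&=\tfrac32\big(H_++2yo_+\,g\times e\big)+y^2(K_2m+K_1a+K_0)\\
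&\qquad+wy^2\big(y^2H_-+2yo_-\,g\times e\big)\\
&\geq y^2\big(K_2a^2+K_1a+K_0+(K_2-K_3)(g\times e)^2\big),
\end{align*}
where
\begin{align*}
K_2&=\tfrac{29}6+\tfrac12\psi^2-L_1^2,& K_0&=\tfrac43+\tfrac83\psi^2+(1+\psi^2)c+\tfrac32R_0-L_2^2,\\
K_1&=4\psi\psi'-2-2\psi^2-2L_1L_2,& K_3&=\frac{3o_+^2}{2c-1}+\frac{w\,o_-^2}{c/3+R_0-1/10}.
\end{align*}
These are explicit functions of $\nu\in[0,1]$. The first block of the following table encloses the values of the elementary functions above on five intervals. The other two blocks follow from it by interval arithmetic, with $c$ and $R_0$ evaluated at the left endpoint.

{\footnotesize
$$\setlength{\arraycolsep}{3pt}
\begin{array}{c|ccccc}
\nu&[0,.28]&[.28,.6]&[.6,.8]&[.8,.96]&[.96,1]\\\hline
\psi^2&[.44,.85]&[.84,1.29]&[1.28,1.44]&[1.31,1.45]&[1,1.32]\\
\psi\psi'&[.66,.73]&[.45,.72]&[.08,.46]&[-.42,.08]&[-.67,-.41]\\
D_1&[.23,.84]&[-.43,.24]&[-.66,-.42]&[-.67,-.47]&[-.48,0]\\
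D_2&[-1.32,-1]&[-1.34,-1.18]&[-1.18,-.78]&[-.79,-.23]&[-.24,0]\\
D_3&[.74,.89]&[.47,.75]&[.26,.48]&[.06,.27]&[0,.07]\\
V_1&[.3,.34]&[.21,.31]&[.12,.22]&[.02,.12]&[0,.03]\\
V_2&[1.05,2]&[.2,1.06]&[-.14,.2]&[-.2,-.13]&[-.17,0]\\
V_3&[.45,.89]&[.12,.46]&[0,.13]&[-.03,0]&[-.02,.01]\\
P_1&[1.5,1.91]&[1.9,2.1]&[2.06,2.1]&[1.97,2.06]&[1.96,2]\\
P_2&[-2.45,-1.35]&[-1.36,-.46]&[-.47,-.35]&[-1.09,-.4]&[-2,-1.08]\\
P_3&[1.33,1.61]&[1.04,1.6]&[.35,1.05]&[-.28,.36]&[-.35,-.27]\\\hline
L_1&[.58,1]&[.59,.82]&[.67,.76]&[.66,.73]&[.65,.69]\\
L_2&[1.14,1.64]&[1.47,1.85]&[1.8,1.88]&[1.63,1.88]&[1.33,1.65]\\
L_3&[-.06,.34]&[.1,.5]&[.07,.37]&[-.1,.14]&[-.12,-.08]\\\hline
K_2\geq&4.05&4.5&4.8&4.9&4.8\\
|K_1|\leq&4.4&5.9&7.5&9.4&9.6\\
K_0\geq&1.7&2.6&4.7&5.2&5.1\\
K_3\leq&3.9&2&2.2&3.3&3
\end{array}$$}

\noindent In every column $K_3<K_2$ and $K_1^2<4K_0K_2$. This completes the proof.
\end{proof}

\section{Applications}
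\subsection{The Gauss map of a complete stable surface}
\begin{theorem}\label{sign}
Let $\Sigma$ be a complete stable $H$-surface in $\E$, with $H^2+\tau^2>0$ and $4H^2+\kappa\geq0$. Then either $\nu\equiv0$ or $\nu$ has no zeros.
\end{theorem}
\begin{proof}
On a compact or parabolic stable surface, a bounded solution of $\Delta f+qf=0$ vanishes either everywhere or nowhere \cite{MPRo}. So we may assume that $\Sigma$ is not compact. By \cite{FS} there is $u>0$ with $\Delta u+qu=0$. It lifts to the universal cover, which is therefore stable. Thus we may assume that $\Sigma$ is a non-parabolic plane and that $\nu\not\equiv0$. We normalize as in Section 2.

A complete two-sided stable $H$-surface in a complete $3$-manifold of bounded sectional curvature has bounded second fundamental form \cite{RST}. Hence $A$ and $K$ are bounded, and $\Sigma$ is locally a graph over discs of a fixed size. In particular its injectivity radius is positive. By the Harnack inequality and interior estimates, $X=\nabla\log u$ is bounded. So Sections 3 and 4 apply.

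Consider the following path of triples. Start with $(E_+,E_-,\lambda)$, where $\beta=3/2$ and $\lambda\geq\max\{\frac43,\frac32\sup|X|\}$. Decrease $\lambda$ to $4/3$. Follow the triples of Proposition \ref{bridge} from $\theta=\infty$ to $\theta=0$. Finally, follow $(Z^k_+,Z^k_-,2k)$ from $k=2/3$ to any given smaller positive value. We apply Lemma \ref{glue}, with cut-off parameter $2/3$ on the first two parts and $k$ on the last one. The resulting connections depend continuously on the parameter in the uniform norm. By compactness, their curvatures have a common positive lower bound. If $\Phi_k$ denotes the last connection, Proposition \ref{rotation} gives
\begin{equation}\label{bound}
\rot_{\Phi_k}(D)\leq2\pi\qquad\text{for every disc $D$ and every }0<k\leq2/3 .
\end{equation}

Changing the signs of $\nu$ and $T$ if necessary, we may assume that $\{0<\nu<1\}$ is not empty. Let $D$ be a disc in this set. By \eqref{Om}, \eqref{Zm} and \eqref{Zp}, the form $k\Omega$ converges as $k\to0$, uniformly on $D$ and in $\alpha$, to $*(\nu\nabla\nu-\nu^2X)$. Therefore
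$$\lim_{k\to0}k\rot_{\Phi_k}(D)=\int_D\dv(\nu\nabla\nu-\nu^2X)\,d\Sigma=\int_D|\nabla\nu-\nu X|^2\,d\Sigma .$$
By \eqref{bound} the last integral vanishes. So $\nu/u$ is a positive constant on $D$, and by unique continuation on all of $\Sigma$.
\end{proof}

\subsection{The classification.}
Complete $H$-surfaces on which $\nu$ has no zeros are well understood. If $4H^2+\kappa>0$, they are the horizontal slices of $\mathbb{S}^2(\kappa)\times\R$. If $4H^2+\kappa=0$, they are entire graphs. See \cite{HRS} for $\mathbb{H}^2\times\R$, \cite{DH} for $\Nil$, and \cite{DHM,MPRo,MR} for the general case.

\begin{theorem}\label{main}
Assume $H^2+\tau^2>0$.
\begin{itemize}
\item[(i)] If $4H^2+\kappa>0$, there is no complete stable $H$-surface in $\E$.
\item[(ii)] If $4H^2+\kappa=0$, the complete stable $H$-surfaces in $\E$ are exactly the entire $H$-graphs and the vertical cylinders over straight lines {\rm(}$\kappa=0${\rm)} or horocycles {\rm(}$\kappa<0${\rm)}.
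\end{itemize}
\end{theorem}
\begin{proof}
Let $\Sigma$ be complete and stable. If $\nu$ has no zeros, we apply the results just quoted; the slices are excluded because they have $H=\tau=0$. Otherwise $\nu\equiv0$ by Theorem \ref{sign}, and $\Sigma$ is a vertical cylinder over a complete curve of geodesic curvature $2H$. By \eqref{system} and \eqref{Kq}, it is flat and $q=\delta$. A complete flat surface with this potential is stable if and only if $\delta\leq0$. Hence $\delta=0$, and the curve is a line or a horocycle. Conversely, these cylinders are stable, and so are entire graphs, since $|\nu|$ is a positive Jacobi function on them.
\end{proof}

\begin{corollary}
In $\mathbb{H}^2\times\R$, every complete stable $H$-surface has $|H|\leq1/2$. If $|H|=1/2$, it is an entire graph or a horocylinder.
\end{corollary}

\begin{corollary}{\rm(Stable Bernstein theorem in $\Nil$)}
Every complete stable $H$-surface in $\Nil$ is minimal, and it is a vertical plane or an entire graph.
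\end{corollary}

\begin{corollary}
No Berger sphere contains a complete stable $H$-surface, for any value of $H$.
\end{corollary}

\begin{corollary}{\rm(Radius estimate)}
If $H^2+\tau^2>0$ and $4H^2+\kappa>0$, there is a constant $d=d(\kappa,\tau,H)$ such that every point of a compact stable $H$-surface with boundary lies within intrinsic distance $d$ of the boundary.
\end{corollary}
\begin{proof}
Otherwise there are stable geodesic balls with radii tending to infinity, and we may move their centres to a fixed point. Each carries a positive Jacobi function equal to $1$ at the centre. By the interior curvature estimate of \cite{RST} and the Harnack inequality, a subsequence converges to a complete $H$-surface with a positive Jacobi function. This contradicts Theorem \ref{main}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{D} B. Daniel, Isometric immersions into 3-dimensional homogeneous manifolds, Comment. Math. Helv. 82 (2007).
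\bibitem{D2} B. Daniel, The Gauss map of minimal surfaces in the Heisenberg group, Int. Math. Res. Not. (2011).
\bibitem{DH} B. Daniel and L. Hauswirth, Half-space theorem, embedded minimal annuli and minimal graphs in the Heisenberg group, Proc. Lond. Math. Soc. 98 (2009).
\bibitem{DHM} B. Daniel, L. Hauswirth and P. Mira, Constant mean curvature surfaces in homogeneous 3-manifolds, lecture notes, KIAS, Seoul, 2009.
\bibitem{DMR} B. Daniel, W. H. Meeks III and H. Rosenberg, Half-space theorems for minimal surfaces in $\mathrm{Nil}_3$ and $\mathrm{Sol}_3$, J. Differential Geom. 88 (2011).
\bibitem{ET} Y. Eliashberg and W. Thurston, Confoliations, University Lecture Series 13, Amer. Math. Soc., 1998.
\bibitem{EM} J. M. Espinar and P. Mira, The isoperimetric problem in the Riemannian Heisenberg 3-space, arXiv:2611.08309.
\bibitem{FM} I. Fern\'andez and P. Mira, Harmonic maps and constant mean curvature surfaces in $\mathbb{H}^2\times\R$, Amer. J. Math. 129 (2007).
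\bibitem{FS} D. Fischer-Colbrie and R. Schoen, The structure of complete stable minimal surfaces in 3-manifolds of nonnegative scalar curvature, Comm. Pure Appl. Math. 33 (1980).
\bibitem{F} R. L. Foote, Geometry of the Prytz planimeter, Rep. Math. Phys. 42 (1998).
\bibitem{HRS} L. Hauswirth, H. Rosenberg and J. Spruck, On complete mean curvature $1/2$ surfaces in $\mathbb{H}^2\times\R$, Comm. Anal. Geom. 16 (2008).
\bibitem{Ma} J. M. Manzano, Total curvature and area growth of entire minimal graphs in Heisenberg space, arXiv:2611.31046.
\bibitem{MPRo} J. M. Manzano, J. P\'erez and M. M. Rodr\'iguez, Parabolic stable surfaces with constant mean curvature, Calc. Var. Partial Differential Equations 42 (2011).
\bibitem{MR} J. M. Manzano and M. M. Rodr\'iguez, On complete constant mean curvature vertical multigraphs in $\E$, J. Geom. Anal. 25 (2015).
\bibitem{MM} A. Mart\'inez and A. L. Mart\'inez-Trivi\~no, A Weierstrass type representation for translating solitons and singular minimal surfaces, arXiv preprint, 2022.
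\bibitem{MP} W. H. Meeks III and J. P\'erez, Constant mean curvature surfaces in metric Lie groups, Contemp. Math. 570 (2012).
\bibitem{MPR} W. H. Meeks III, J. P\'erez and A. Ros, Stable constant mean curvature surfaces, Handbook of Geometric Analysis 1, International Press, 2008, 301--380.
\bibitem{NR} B. Nelli and H. Rosenberg, Global properties of constant mean curvature surfaces in $\mathbb{H}^2\times\R$, Pacific J. Math. 226 (2006).
\bibitem{R} H. Rosenberg, Constant mean curvature surfaces in homogeneously regular 3-manifolds, Bull. Austral. Math. Soc. 74 (2006).
\bibitem{RST} H. Rosenberg, R. Souam and E. Toubiana, General curvature estimates for stable $H$-surfaces in 3-manifolds and applications, J. Differential Geom. 84 (2010).
\end{thebibliography}
\end{document}
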